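\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Op}{\mathsf{Op}_h}
\newcommand{\Ar}{\mathcal A}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N_h}
\newcommand{\Sy}{\mathscr S}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Magnetic equidistribution across KAM tori}
\author{Claude}
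\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the magnetic Laplacian on a two-torus with an arbitrary smooth metric and an arbitrary smooth field of flux $2\pi d\neq0$. Suppose that KAM tori fill a proportion $\kappa>0$ of the unit cotangent bundle. We prove that each eigenfunction has asymptotically the same density on all these tori, and that on average these densities account for the whole mass of the KAM set. They satisfy a trace formula without oscillating terms up to the fraction $\kappa/|d|$ of the Heisenberg time. The spectrum has bounded gaps: $\limsup(E_{n+|d|}-E_n)\le4\pi|d|/(\kappa\,\mathrm{Area})$, and this constant is optimal. Thus localization on invariant tori and Poisson statistics both fail for an open set of metrics and every field of nonzero flux.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the high-energy behaviour of a charged quantum particle on $M=\R^2/\Z^2$, equipped with an \emph{arbitrary} smooth Riemannian metric $g$ of area $\Ar$. Let $L\to M$ be a Hermitian line bundle with a unitary connection $\nabla$ of curvature $-iB\,\dd\mathrm{vol}_g$. The magnetic field $B\in\mathcal C^\infty(M,\R)$ may change sign. We only assume that its flux is nonzero, and we orient $M$ so that
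\[
\int_MB\,\dd\mathrm{vol}_g=2\pi d,\qquad d\in\{1,2,\dots\}.
\]
Given $V\in\mathcal C^\infty(M,\R)$, set
\[
P=\nabla^*\nabla+V .
\]
Let $E_1\le E_2\le\cdots$ be the eigenvalues of $P$ and let $(u_n)$ be any orthonormal basis with $Pu_n=E_nu_n$. By Weyl's law, the mean density of the spectrum is $\Ar/4\pi$. We define
\[
T:=\frac{\Ar}{2d}.
\]
For a constant field on a flat torus, $T$ is the cyclotron period and $2\pi/T$ is the distance between Landau levels. In general, $d\,T=\Ar/2$ is the Heisenberg time of $e^{-itP}$, that is, $2\pi$ times the mean density.

When $g$ is flat and $B>0$, Morin and Rivi\`ere \cite{MR} proved quantum unique ergodicity, and Lechaux \cite{Le} described the long-time dynamics behind it. The field slowly pushes the particle through the smooth family of invariant tori of the geodesic flow. A perturbation of the metric typically leaves only a Cantor family of tori. They are separated by zones containing elliptic islands and hyperbolic sets, where no general description of the quantum evolution is available beyond logarithmic times. We show that the magnetic mechanism survives, and our proof uses no information on these zones.

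Let $\varphi^t$ be the geodesic flow on $S^*M$ and let $\mu$ be the Liouville probability measure.

\begin{definition}\label{d:kam}
A \emph{KAM torus} is the image of a smooth map $\iota:\T^2\to S^*M$ whose projection to $M$ is a diffeomorphism, and which satisfies $\varphi^t(\iota(\vartheta))=\iota(\vartheta+t\omega)$ for a Diophantine vector $\omega$. This means that, for some $\gamma,\tau>0$,
\begin{equation}\label{e:dioph}
|k\cdot\omega|\ge\gamma|k|^{-\tau}\qquad\text{for all }k\in\Z^2\setminus\{0\}.
\end{equation}
We denote by $\KK$ the union of all KAM tori and we set $\kappa:=\mu(\KK)$.
\end{definition}

The number $\kappa$ depends only on $g$. It tends to $1$ when $g$ tends to a flat metric in the $\mathcal C^\infty$ topology, by the KAM theorem (Appendix~\ref{a:kam}). It is positive for every Liouville metric (Section~\ref{s:bands}). Our first result involves only the spectrum.

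\begin{theorem}[Bounded gaps]\label{t:gaps}
If $\kappa>0$, then
\begin{equation}\label{e:gaps}
\limsup_{n\to\infty}\,(E_{n+d}-E_n)\le\frac{4\pi d}{\kappa\Ar}.
\end{equation}
\end{theorem}

Equality holds for Landau levels. For every other value of $\kappa$, the constant is approached by the examples of Appendix~\ref{a:sharp}. By comparison, H\"ormander's remainder estimate \cite{Ho} gives gaps of size $O(E_n^{1/2})$, and without a magnetic field the gaps are already unbounded on the square torus. The Poisson law predicted for integrable systems \cite{BT} and the Berry--Robnik law predicted for mixed systems \cite{BR} both give positive probability to arbitrarily large gaps. Theorem~\ref{t:gaps} excludes them as soon as $\kappa>0$ and the flux is nonzero.

The second result says that flat magnetic equidistribution is stable, on average, under perturbations of the metric. For $a\in\mathcal C^\infty(S^*M)$, let $W_n(a)$ be the expectation in the state $u_n$ of the quantization of $a$, defined in Section~\ref{s:quant}.

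\begin{theorem}[Nearly flat metrics]\label{t:flat}
If $\kappa>0$, then for every real-valued $a\in\mathcal C^\infty(S^*M)$,
\begin{align*}
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|W_n(a)-\int a\,\dd\mu\Big|&\le4(1-\kappa)\sup|a|,\\
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|\frac{\Ar}{4\pi d}(E_{n+d}-E_n)-1\Big|&\le2(1-\kappa).
\end{align*}
In particular, both limits tend to $0$, uniformly in $\nabla$ and $V$, as $g$ tends to a flat metric.
\end{theorem}

\subsection{The semiclassical context}

A \emph{semiclassical measure} is a limit of $(W_n)$ along a subsequence. It is a $\varphi^t$-invariant probability measure on $S^*M$. Invariance alone puts no restriction on how its mass is shared among the KAM tori. Our main theorem describes this distribution by one number $J_n$ for each eigenfunction.

\begin{theorem}\label{t:main}
Assume that $\kappa>0$. There are numbers $J_n\ge0$, with $\limsup J_n\le1/\kappa$ and $N^{-1}\sum_{n\le N}J_n\to1$, such that the following holds.
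\begin{enumerate}
\item[(i)] \textbf{A common density on all tori.} For every nonnegative $a\in\mathcal C^\infty(S^*M)$,
\[
\liminf_{n\to\infty}\Big(W_n(a)-J_n\int_\KK a\,\dd\mu\Big)\ge0 .
\]
\item[(ii)] \textbf{No other mass on the KAM set, on average.} For every real-valued $a\in\mathcal C^\infty(S^*M)$,
\[
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\Big|W_n(a)-J_n\int_\KK a\,\dd\mu\Big|\le\int_{S^*M\setminus\KK}|a|\,\dd\mu .
\]
\item[(iii)] \textbf{A trace formula at the Heisenberg scale.} Let $f$ be a Schwartz function such that $\widehat f(t)=\int e^{-itx}f(x)\,\dd x$ is supported in $(-\kappa T,\kappa T)$. Then
\begin{equation}\label{e:trace}
\lim_{E\to+\infty}\sum_nJ_nf(E_n-E)=\frac{\Ar}{4\pi}\int_\R f .
\end{equation}
Moreover, for every $R>0$,
\begin{equation}\label{e:weyl}
\limsup_{E\to+\infty}\Big|\sum_{E\le E_n\le E+R}J_n-\frac{\Ar R}{4\pi}\Big|\le\frac d\kappa .
\end{equation}
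\end{enumerate}
\end{theorem}

The number $J_n$ is the density of $u_n$ in a neighbourhood of width $E_n^{-1/20}$ of a KAM torus. Proposition~\ref{p:current} shows, for \emph{every} eigenfunction, that the choice of the torus does not matter. Item (iii) involves no averaging in $E$: it holds in all high-energy windows of fixed length.

\begin{corollary}[Eigenfunctions]\label{c:eigen}
If $\kappa>0$, every eigenbasis has a subsequence of lower density at least $\kappa/2$ all of whose semiclassical measures $\nu$ satisfy $\nu\ge\frac12\mu|_\KK$.
\end{corollary}

Where the invariant tori form a smooth family and the field is positive, no averaging over eigenfunctions is needed, and one can treat arbitrary solutions of the Schr\"odinger equation. Call \emph{band} the image of a smooth embedding $(x,s)\mapsto(x,\eta_s(x))$ of $M\times(s_0,s_1)$ into $S^*M$ whose leaves $\{s=\mathrm{const}\}$ are invariant. We label the leaves by a coordinate $I$ which increases under clockwise rotation of the fibres and sends $\mu$ to the Lebesgue measure. On the band, we write $\mu=\int m_I\,\dd I$, with $m_I$ a probability measure on the leaf. Let $\mathcal U$ be the union of all bands.

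As in \cite{Le}, consider normalized solutions of $ih\partial_tu_h=h^2Pu_h$ with $u_h(0)=\one_{[e_1,e_2]}(h^2P)u_h(0)+o(1)$, where $0<e_1<e_2$. Given a time scale $\tau_h$, the Wigner distributions of $u_h(t\tau_h)$ converge along a subsequence, as distributions in $(t,x,\xi)$, to $\widetilde\nu_t\otimes\dd t$. Here $\widetilde\nu_t$ is a probability measure; see \cite{Ma,Le}. Let $\nu_t$ be its image on $S^*M$ under $(x,\xi)\mapsto(x,\xi/|\xi|_g)$.

\begin{theorem}\label{t:bands}
Assume that $B>0$ everywhere.
\begin{enumerate}
\item[(i)] If $\tau_h=h^{-1}$, then on each band $\nu_t=\int m_I\,\lambda_t(\dd I)$ for a.e.\ $t$, and $\partial_t\lambda_t+T^{-1}\partial_I\lambda_t=0$.
\item[(ii)] If $\tau_h\gg h^{-1}$, then for a.e.\ $t$ there is $J(t)\ge0$ such that $\nu_t|_{\mathcal U}=J(t)\,\mu|_{\mathcal U}$.
\end{enumerate}
In particular, every semiclassical measure of the eigenfunctions is a constant multiple of $\mu$ on $\mathcal U$.
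\end{theorem}

The constant is the same on all components of $\mathcal U$. For a flat metric $\mathcal U=S^*M$, and we recover the quantum unique ergodicity theorem of \cite{MR} for positive fields.

We do not prove quantum unique ergodicity for curved metrics. It is not to be expected in general, since stable closed geodesics carry quasimodes whatever the field. We also do not describe the eigenfunctions outside $\KK\cup\mathcal U$.

\subsection{Relation to previous works}

\subsubsection*{Semiclassical measures of non-ergodic systems}

For ergodic flows, most eigenfunctions equidistribute \cite{Sh,Ze,CdV85}. For other flows, Percival \cite{Pe} and Berry \cite{Be} predicted that eigenfunctions follow the invariant regions of phase space, with regular states sitting on single tori; see the survey \cite{Ri}. Corollary~\ref{c:eigen} shows that concentration on ergodic components fails for an open set of metrics once the flux is nonzero. Near a flat metric it fails for all but a small proportion of the eigenfunctions. The weaker assertion that most eigenfunctions live either on $\KK$ as a whole or on its complement is not decided here.

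\subsubsection*{Quantization of KAM systems}

For scalar operators, quasimodes concentrated on invariant tori were constructed by Lazutkin \cite{La}, Colin de Verdi\`ere \cite{CdV77} and Popov \cite{Po}. For almost every parameter in suitable Gevrey families, Gomes \cite{Go} deduced the failure of quantum ergodicity, and Gomes and Hassell \cite{GH} found semiclassical measures charging individual tori in dimension two. These results rely on Bohr--Sommerfeld conditions. In our setting the pull-back of $L$ to a KAM torus is nontrivial, so it has no nonvanishing section, and that construction is unavailable. Theorem~\ref{t:main} describes what replaces it.

\subsubsection*{Magnetic semiclassical problems}

The idea that the subprincipal magnetic term moves mass across invariant tori is due to Morin and Rivi\`ere \cite{MR}. The resulting transport equation at times $h^{-1}$ is due to Lechaux \cite{Le}. In both works the principal symbol depends only on $\xi$. They also cover some fields that change sign, and time scales between $h^{-1/2}$ and $h^{-1}$, which Theorem~\ref{t:bands} does not.

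Several of our tools are borrowed from elsewhere. The approximate first integrals of Section~\ref{s:collars} are a form of the Birkhoff normal form. The operators of Section~\ref{s:ladder} are a phase-space version of Laughlin's flux insertion \cite{Lau}. We count the states they transport by the flow of a unitary matrix in the sense of Kitaev \cite[Appendix~C]{Ki}, which is an index of a pair of projections \cite{ASS}. Section~\ref{s:bands} uses a positive commutator in the spirit of Kato \cite{Ka}.

\subsection{Strategy of the proof}

\noindent\textbf{Conservation of the current.}
Near a KAM torus there is a function $I$, vanishing on the torus, which is conserved up to an error $O(I^\infty)$. Put $r=h^{1/10}$. Consider a symbol that rises from $0$ to $1$ across a collar of width $r$ around one torus, and falls back to $0$ across a collar around another. It is conserved up to $O(h^\infty)$ by the geodesic flow, whatever happens between the two tori, because it is constant there. Its commutator with $P$ is therefore the difference of two magnetic currents. Each current is the local density times a mean speed, and this speed equals $1/T$ on every torus since it is given by the flux. For an eigenfunction the two densities must agree.

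\medskip
\noindent\textbf{Ladder operators.}
We cover most of $\KK$ by about $\kappa/r$ disjoint collars. Let $\Theta$ be a circle-valued function that grows by the same amount across each collar and is locally constant elsewhere. A quantization $S$ of $e^{2\pi i\Theta}$ satisfies $S^*PS\approx P+Q$, with $0\le Q\le2\pi/(\kappa T)$ approximately. It carries exactly $d$ states across every energy level. Theorem~\ref{t:gaps} then follows from the min-max principle.

\medskip
\noindent\textbf{The Heisenberg scale.}
For integer $s$, the operator $P+sQ$ is approximately conjugate to $P$. On the other hand, $e^{it(P+sQ)}$ is a band-limited function of $s$, and its band has length less than $2\pi$ when $|t|<\kappa T$. Its derivative at $s=0$ is then determined by its values at the integers. Taking traces gives \eqref{e:trace}, without any long-time Egorov theorem.

\subsection{Structure of the paper}

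Section~\ref{s:quant} fixes the quantization and Section~\ref{s:collars} constructs the collars. Section~\ref{s:current} proves items (i) and (ii) of Theorem~\ref{t:main}, and Corollary~\ref{c:eigen}. Section~\ref{s:ladder} proves item (iii) and Theorems~\ref{t:gaps} and~\ref{t:flat}. Theorem~\ref{t:bands} is proved in Section~\ref{s:bands}. The appendix discusses the set $\KK$ and the optimality of \eqref{e:gaps}.

\section{Magnetic field and quantization}\label{s:quant}

We realize sections of $L$ as magnetically periodic functions on $\R^2$, as in \cite{MR,Le}. Then $\nabla=\dd-iA$, where $A=A^0+A^{\mathrm{per}}$ is the sum of a linear and a periodic one-form, and $\dd A=B\,\dd\mathrm{vol}_g$. Multiplying sections by $(\det g)^{1/4}$, we use the measure $\dd x$.

For $a\in\mathcal C^\infty(T^*M)$, let $\Op(a)$ be the semiclassical Weyl quantization of $a(x,\xi-hA(x))$. In the notation of \cite{MR}, this is $\Op^B(a(x,\xi-hA^{\mathrm{per}}(x)))$, so it acts on sections of $L$. With $p(x,\xi)=|\xi|_g^2$, one has
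\[
h^2P=\Op(p)+h^2q(x)
\]
for a smooth real-valued function $q$.

Functions on $S^*M$ are extended to $T^*M\setminus0$ by homogeneity of degree $0$. Let $X$ be the generator of $\varphi^t$, so that the Hamiltonian field $H_p$ acts on such functions as $2|\xi|_gX$. Let $\partial_\theta$ generate the clockwise rotation of the fibres. The substitution $\xi\mapsto\xi-hA(x)$ turns the Poisson bracket into
\[
\{a,b\}_h=\{a,b\}-hB\sqrt{\det g}\,\big(\partial_{\xi_1}a\,\partial_{\xi_2}b-\partial_{\xi_2}a\,\partial_{\xi_1}b\big).
\]
In particular,
\[
\{p,\cdot\}_h=H_p+hY,\qquad Y:=2B\,\partial_\theta .
\]
Both $H_p$ and $Y$ annihilate functions of $p$.

From now on we write
\[
r:=h^{1/10}.
\]
Let $\Sy$ be the class of $h$-dependent symbols supported in $\{1/8\le p\le8\}$ and satisfying $|\partial^\alpha a|\le C_\alpha r^{-|\alpha|}$. In a local trivialization, $\Op$ is the usual Weyl quantization. The standard calculus \cite[Chapters~4 and~14]{Zw} therefore gives the following facts, uniformly on bounded subsets of $\Sy$. The remainders $O(h^\infty)$ are smoothing.
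\begin{enumerate}
\item[(Q1)] $\Op(a)^*=\Op(\bar a)$ and $\|\Op(a)\|\le\sup|a|+o(1)$. If $a\ge0$, then $\Op(a)\ge-o(1)$.
\item[(Q2)] There is $e\in\Sy$, supported in $\supp\dd a\cap\supp\dd b$, such that
\[
\Op(a)\Op(b)=\Op\Big(ab+\frac h{2i}\{a,b\}_h+h^2r^{-4}e\Big)+O(h^\infty).
\]
\item[(Q3)] There is $e\in\Sy$, supported in $\supp\dd a$, such that
\[
i[P,\Op(a)]=\Op\big(h^{-1}H_pa+Ya+hr^{-3}e\big)+O(h^\infty).
\]
\item[(Q4)] Let $D,D'$ be fixed intervals at positive distance. Then $\one_D(h^2P)\Op(a)\one_{D'}(h^2P)=O(h^\infty)$. If $a$ is supported in $p^{-1}(D)$, then $\Op(a)\one_{D'}(h^2P)=O(h^\infty)$.
\item[(Q5)] For $f\in\mathcal C_c^\infty(\R)$, one has $h^2\Tr\big(f(h^2P)\Op(a)\big)=(2\pi)^{-2}\int f(p)\,a\,\dd x\,\dd\xi+O(hr^{-2})$.
\end{enumerate}

Fix $\psi\in\mathcal C_c^\infty((1/4,4),[0,1])$ equal to $1$ on $[1/2,2]$. For a function $a$ on $S^*M$, set $\widehat a=\Op(\psi(p)a)$. Let
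\[
\NN:=\{n:\ 2/3\le h^2E_n\le3/2\},\qquad W_n(a):=\langle\widehat au_n,u_n\rangle\quad(n\in\NN).
\]
The set $\NN$ has $O(h^{-2})$ elements. By homogeneity and (Q4), two values of $h$ for which $n\in\NN$ give the same vector $\widehat au_n$ up to $O(h^\infty)$. In the introduction, $h=E_n^{-1/2}$. We call $\{1/2<p<2\}$ the \emph{shell}. By (Q4), changing a symbol $\sigma\in\Sy$ outside the shell changes $\Op(\sigma)u_n$ by $O(h^\infty)$ for $n\in\NN$.

\section{Collars around KAM tori}\label{s:collars}

A set $\FF$ of KAM tori is a \emph{uniform family} if it is parametrized by a compact set of pairs $(\iota,\omega)\in\mathcal C^\infty(\T^2,S^*M)\times\R^2$ satisfying \eqref{e:dioph} with the same $\gamma$ and $\tau$. Its union $K$ is compact. By Lemma~\ref{l:exhaust}, $\mu(K)$ can be made arbitrarily close to $\kappa$. We fix a reference KAM torus $\Lambda_0$ and include it in every family.

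We repeatedly use the following consequence of \eqref{e:dioph} and Fourier series. If $e\in\mathcal C^\infty(\T^2)$ has mean zero, then $\omega\cdot\partial_\vartheta b=e$ has a smooth solution, with bounds depending only on $\gamma$, $\tau$ and bounds on $e$.

\subsection{Approximate first integrals}

\begin{lemma}\label{l:integral}
Let $\FF$ be a uniform family. There is $\varepsilon_0>0$ such that each $\Lambda\in\FF$ has a neighbourhood with coordinates $(\vartheta,I)\in\T^2\times(-\varepsilon_0,\varepsilon_0)$ in which $\iota(\vartheta)=(\vartheta,0)$, $\partial_\theta\vartheta=0$, $\partial_\theta I>0$, and
\begin{equation}\label{e:integral}
XI=O(I^\infty),\qquad\dd\mu=(1+O(I))\,\dd\vartheta\,\dd I,\qquad\int_{\T^2}YI(\vartheta,0)\,\dd\vartheta=\frac1T .
\end{equation}
These estimates, and the bounds on all derivatives of the charts and of their inverses, are uniform in $\Lambda$.
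\end{lemma}

\begin{proof}
Let $\rho(\vartheta)\,\dd\vartheta$ be the pull-back to $\T^2$ of the measure $\dd\mathrm{vol}_g/(2\pi\Ar)$. Give the coordinates $(\vartheta,y)$ to the point obtained by rotating $\iota(\vartheta)$ through the angle $y/\rho(\vartheta)$. Then $\dd\mu=\dd\vartheta\,\dd y$. The field $X$ is divergence free and equals $\omega\cdot\partial_\vartheta$ on $\{y=0\}$. Hence $Xy=O(y^2)$.

Start from $I^{(2)}=y$, and suppose that $I^{(k)}=y+O(y^2)$ satisfies $XI^{(k)}=y^ke(\vartheta)+O(y^{k+1})$. Take $\chi\in\mathcal C_c^\infty((0,1))$, nonnegative and nonzero, and put $G(s)=-\int_s^\infty\chi$. Since $X$ is tangent to $\{y=0\}$, the divergence theorem gives, for small $\varepsilon>0$,
\[
0=\int_{\{y\ge0\}}X\big(G(I^{(k)}/\varepsilon)\big)\,\dd\mu=\varepsilon^k\Big(\int s^k\chi(s)\,\dd s\int_{\T^2}e\,\dd\vartheta+O(\varepsilon)\Big).
\]
Thus $e$ has mean zero. Solve $\omega\cdot\partial_\vartheta b=-e$ and set $I^{(k+1)}=I^{(k)}+y^kb(\vartheta)$. As $Xy=O(y^2)$, we get $XI^{(k+1)}=O(y^{k+1})$.

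Each coefficient of this formal series is bounded in $\mathcal C^\infty(\T^2)$, uniformly in $\Lambda$. Borel's construction can therefore be carried out with cutoffs independent of $\Lambda$. It yields $I=y+O(y^2)$ with the first two properties in \eqref{e:integral}. Finally, $YI=2B\rho$ on $\Lambda$, and
\[
\int_{\T^2}2B\rho\,\dd\vartheta=\frac1{\pi\Ar}\int_MB\,\dd\mathrm{vol}_g=\frac{2d}{\Ar}=\frac1T.\qedhere
\]
\end{proof}

We write $I_\Lambda$ for this function. The function $I_0=I_{\Lambda_0}$ is chosen once and for all, together with a real-valued $\chi_0\in\mathcal C_c^\infty((-1,1))$ such that $\int\chi_0^2=1$.

Distinct KAM tori are disjoint, because the flow is minimal on each of them. For $\Lambda\ne\Lambda'$, let $(\Lambda,\Lambda')$ be the open region swept out by moving $\Lambda$ along $\partial_\theta$ until it meets $\Lambda'$, fibre by fibre. Set $(\Lambda,\Lambda)=\emptyset$.

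For $\chi\in\mathcal C_c^\infty(\R)$ and small $r$, extend the closed one-form
\[
\alpha_{\Lambda,\chi}=r^{-1}\chi(I_\Lambda/r)\,\dd I_\Lambda
\]
by zero to $S^*M$. The form $\alpha_0=\alpha_{\Lambda_0,\chi_0^2}$ has integer periods, since it is the differential of an $\R/\Z$-valued function. With $\beta=\int\chi$, we have
\begin{equation}\label{e:exact}
\alpha_{\Lambda,\chi}-\beta\alpha_0=\dd G,\qquad\psi(p)G\in\Sy .
\end{equation}
Indeed, take
\[
G=\beta\one_{(\Lambda,\Lambda_0)}+\Big[\int_{-\infty}^{I_\Lambda/r}\chi-\beta\one_{\{I_\Lambda>0\}}\Big]-\beta\Big[\int_{-\infty}^{I_0/r}\chi_0^2-\one_{\{I_0>0\}}\Big],
\]
where the brackets are extended by zero outside their charts. The jumps across $\Lambda$ and $\Lambda_0$ cancel, so $G$ extends smoothly across these tori. It is bounded uniformly in $r$ and $\Lambda$.

\subsection{Packing the KAM set with collars}

\begin{lemma}\label{l:packing}
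Let $\FF$ be a uniform family with union $K$, and let $\chi\in\mathcal C_c^\infty((0,1),[0,1])$. For small $r$, there are $\Lambda_1,\dots,\Lambda_m\in\FF$, with
\[
\mu(K)-r\le mr\le1,
\]
such that the functions $c_j=\chi(I_{\Lambda_j}/r)$ have disjoint supports. Their sum $c$ satisfies
\begin{equation}\label{e:packing}
\limsup_{h\to0}\|c-\one_K\|_{L^1(\mu)}\le1-\int\chi .
\end{equation}
\end{lemma}

\begin{proof}
Choose $s<1$ with $\supp\chi\subset(0,s]$. We claim that, for small $r$,
\begin{equation}\label{e:separate}
\mu\big((\Lambda,\Lambda')\big)\ge r\quad\Longrightarrow\quad\{0<I_\Lambda\le sr\}\subset(\Lambda,\Lambda').
\end{equation}
If the inclusion fails, $\Lambda'$ contains a point with $0<I_\Lambda\le sr$. By \eqref{e:dioph}, there is $N$ such that every orbit segment of length $r^{-N}$ in $\Lambda'$ is $r^2$-dense in $\Lambda'$. To see this, solve the cohomological equation for a bump function of width $r^2$ minus its mean. By \eqref{e:integral}, $I_\Lambda$ varies by $O(r^2)$ along the segment issued from our point. Hence $\Lambda'\subset\{|I_\Lambda|\le sr+O(r^2)\}$. Since $\Lambda'$ is connected and disjoint from $\Lambda$, it lies on the side $I_\Lambda>0$. Thus $\mu((\Lambda,\Lambda'))\le sr+O(r^2)<r$, which proves \eqref{e:separate}.

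Put $v(\Lambda)=\mu((\Lambda_0,\Lambda))\in[0,1)$. The set $v(\FF)$ is compact in $\R/\Z$. Let $\Lambda_1=\Lambda_0$. Given $\Lambda_j$, choose $\Lambda_{j+1}$ with the least value of $v$ in $[v(\Lambda_j)+r,1-r]$, and stop when there is none. The values $v(\Lambda_j)$ are $r$-separated in $\R/\Z$. So $mr\le1$, and \eqref{e:separate} shows that the supports are disjoint.

The set $v(\FF)$ is covered by $m+1$ intervals of length $r$, and the tori corresponding to one interval fill a set of measure at most $r$. Hence $\mu(K)\le(m+1)r$. Finally, $0\le c\le1$, the support of $c$ lies within distance $O(r)$ of the compact set $K$, and $\int c\,\dd\mu=mr\int\chi+O(r)$. This gives \eqref{e:packing}.
\end{proof}

\section{The current through the KAM tori}\label{s:current}

We assume $\kappa>0$ in this section and the next. For large $n$, define
\[
J_n:=r^{-1}\big\|\widehat{\chi_0(I_0/r)}\,u_n\big\|^2,\qquad\text{with }h=E_n^{-1/2},\quad r=h^{1/10},
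\]
and set $J_n=0$ for the remaining indices. These numbers do not depend on the choice of a uniform family.

\subsection{Equality of the densities}

In the next statement the main errors are proportional to $J_n$. This will let us sum over a spectral window without knowing how many eigenvalues it contains.

\begin{proposition}\label{p:current}
Let $\FF$ be a uniform family and let $k\ge1$. The following estimates are uniform in $\Lambda\in\FF$ and $n\in\NN$, and for $\sigma$, $a$, $\chi$ in bounded sets.
\begin{enumerate}
\item[(a)] If $\sigma\in\Sy$ is supported, within the shell, in $\{|I_\Lambda|\le kr\}$, then
\[
|\langle\Op(\sigma)u_n,u_n\rangle|\le CrJ_n+O(h^\infty).
\]
\item[(b)] If $a\in\mathcal C^\infty(S^*M)$ and $\chi$ is smooth and supported in $[-k,k]$, then
\[
W_n\big(a\,\chi(I_\Lambda/r)\big)=J_n\int a\,\chi(I_\Lambda/r)\,\dd\mu+O(r^2J_n)+O(h^\infty).
\]
\end{enumerate}
\end{proposition}

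\begin{proof}
We omit the errors $O(h^\infty)$ throughout this proof. For $j\ge1$, let $\zeta_j\in\mathcal C_c^\infty((-j-1,j+1),\R)$ equal $1$ near $[-j,j]$, and put
\[
M_k=\max_{j\le k}\ \sup_{\Lambda\in\FF}\ r^{-1}\big\|\widehat{\zeta_j(I_\Lambda/r)}\,u_n\big\|^2 .
\]
For $\sigma$ as in (a), (Q2) and (Q4) allow us to insert the quantization of $\zeta_k(I_\Lambda/r)$ on both sides of $\Op(\sigma)$. Therefore
\begin{equation}\label{e:local}
|\langle\Op(\sigma)u_n,u_n\rangle|\le CrM_k .
\end{equation}

\medskip\noindent\textbf{1. Averaging along a torus.}
Write $I=I_\Lambda$ and $\bar a=\int a(\vartheta,0)\,\dd\vartheta$, and solve $\omega\cdot\partial_\vartheta b=a(\cdot,0)-\bar a$. The function $a-\bar a-Xb$ vanishes on $\Lambda$. Its product with $\psi(p)\chi(I/r)$ is thus $r$ times a symbol as in (a).

The expectation of a commutator with $P$ in the state $u_n$ is zero. Apply this and (Q3) to the symbol $h\psi(p)b\,\chi(I/r)/(2|\xi|_g)$. Since $XI=O(h^\infty)$ on its support, \eqref{e:local} gives $W_n((Xb)\chi(I/r))=O(hM_k)$. Hence
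\begin{equation}\label{e:step1}
W_n\big(a\,\chi(I/r)\big)=\bar a\,W_n\big(\chi(I/r)\big)+O(r^2M_k).
\end{equation}

\medskip\noindent\textbf{2. Comparing two tori.}
Apply the same argument to $\psi(p)G$, with $G$ as in \eqref{e:exact}. Here $XG=O(h^\infty)$ and
\[
YG=r^{-1}\chi(I/r)\,YI-\beta r^{-1}\chi_0^2(I_0/r)\,YI_0 .
\]
Within the shell, the remainder in (Q3) is supported in the two collars. Splitting it with $\zeta_k(I/r)$ and using \eqref{e:local}, we find $W_n(YG)=O(hr^{-2}M_{k+1})$. By \eqref{e:integral}, the averages of $YI$ on $\Lambda$ and of $YI_0$ on $\Lambda_0$ both equal $1/T\ne0$. Thus \eqref{e:step1} yields
\begin{equation}\label{e:step2}
r^{-1}W_n\big(\chi(I/r)\big)=\mathfrak j\int\chi+O(rM_{k+1}),\qquad\mathfrak j:=r^{-1}W_n\big(\chi_0^2(I_0/r)\big).
\end{equation}

\medskip\noindent\textbf{3. Absorbing the errors.}
For real $\chi$ supported in $[-k,k]$, (Q2) and \eqref{e:local} give
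\begin{equation}\label{e:step3}
\big\|\widehat{\chi(I/r)}\,u_n\big\|^2=W_n\big(\chi^2(I/r)\big)+O(r^2M_k).
\end{equation}
Applying \eqref{e:step3} and \eqref{e:step2} to the functions $\zeta_j$, we get $M_k\le C_k|\mathfrak j|+C_krM_{k+2}$. Since $M_k\le C_kr^{-1}$ for every $k$, iteration gives $M_k\le C_k'|\mathfrak j|$, up to $O(h^\infty)$.

The value $r_n$ of $r$ used to define $J_n$ satisfies $r/r_n\in[1/2,2]$. Apply \eqref{e:step3} and \eqref{e:step2} to $\Lambda_0$ and $\chi(s)=\chi_0(rs/r_n)$. This gives $J_n=\mathfrak j+O(r|\mathfrak j|)$, so $\mathfrak j=J_n+O(rJ_n)$ and $M_k\le CJ_n$. Now (a) follows from \eqref{e:local}. Item (b) follows from \eqref{e:step1} and \eqref{e:step2}, because $\int a\chi(I/r)\,\dd\mu=r\bar a\int\chi+O(r^2)$.
\end{proof}

Let $c$ be as in Lemma~\ref{l:packing}. We call $\sigma\in\Sy$ a \emph{collar symbol} if it is supported, within the shell, in $\supp c$. Summing Proposition~\ref{p:current} over the $m\le1/r$ disjoint collars, we obtain for $n\in\NN$
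\begin{align}
W_n(ac)&=J_n\int ac\,\dd\mu+O(rJ_n)+O(h^\infty),\label{e:sum1}\\
|\langle\Op(\sigma)u_n,u_n\rangle|+\|\Op(\sigma)u_n\|^2&\le CJ_n+O(h^\infty)\qquad\text{for collar symbols }\sigma.\label{e:sum2}
\end{align}
For the second term of \eqref{e:sum2}, note that $\Op(\sigma)^*\Op(\sigma)$ has a collar symbol by (Q2).

\subsection{Consequences for semiclassical measures}

\begin{proof}[Proof of Theorem~\ref{t:main}, except item (iii)]
Let $a\ge0$. By (Q1) and \eqref{e:sum1},
\[
W_n(a)\ge W_n(ac)-o(1)=J_n\Big(\int ac\,\dd\mu+O(r)\Big)-o(1).
\]
By \eqref{e:packing} and Lemma~\ref{l:exhaust}, we can choose $\FF$ and $\chi$ so that $c$ is as close as we wish to $\one_\KK$ in $L^1(\mu)$, for all small $h$. Taking $a=1$ gives $\limsup J_n\le1/\kappa$. Item (i) follows.

Proposition~\ref{p:current} now shows that $J_n=r^{-1}W_n(\chi_0^2(I_0/r))+O(r)$ for $n\in\NN$. By (Q5), for every $f\in\mathcal C_c^\infty((2/3,3/2))$,
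\begin{equation}\label{e:mean}
h^2\sum_nf(h^2E_n)J_n\longrightarrow\frac{\Ar}{4\pi}\int f .
\end{equation}
Since $(J_n)$ is bounded, this and Weyl's law imply $N^{-1}\sum_{n\le N}J_n\to1$. In the same way, $N^{-1}\sum_{n\le N}W_n(b)\to\int b\,\dd\mu$ for every smooth $b$.

Put $D_n(a)=W_n(a)-J_n\int_\KK a\,\dd\mu$. If $b\ge|a|$ is smooth, item (i) applied to $b\pm a$ gives $|D_n(a)|\le D_n(b)+o(1)$. The Ces\`aro means of $D_n(b)$ tend to $\int_{S^*M\setminus\KK}b\,\dd\mu$. Letting $b$ tend uniformly to $|a|$ proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:eigen}]
The sequence $(J_n)$ has mean $1$ and upper limit at most $1/\kappa$. So the set $\{n:J_n\ge1/2\}$ has lower density at least $\kappa/2$. Apply item (i) along this set.
\end{proof}

\section{The spectrum at the Heisenberg scale}\label{s:ladder}

\subsection{Ladder operators}

\begin{proposition}\label{p:ladder}
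Let $0<t_1<\kappa T$. There are operators $Q=Q^*$ and $S_k$, $k\in\Z$, with symbols in $\Sy$ up to $O(h^\infty)$, such that the following holds, with constants depending on $k$.
\begin{enumerate}
\item[(a)] $-o(1)\le Q\le2\pi/t_1+o(1)$.
\item[(b)] The operators $S_k^*S_k$ and $S_kS_k^*$ have full symbol $1$ in the shell, up to $O(h^\infty)$.
\item[(c)] $PS_k=S_k(P+kQ)+rR_k$, with $\|R_k\|\le C$.
\item[(d)] For $n\in\NN$,
\begin{gather*}
\langle Qu_n,u_n\rangle=\frac{2\pi}TJ_n+O(rJ_n)+O(h^\infty),\\
\|Qu_n\|^2+\|R_ku_n\|^2+|\langle R_ku_n,S_ku_n\rangle|\le CJ_n+O(h^\infty).
\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\FF$ and $\chi$ in Lemma~\ref{l:packing} with $T\mu(K)\int\chi>t_1$. Put $\ell=mr\int\chi$, so that $\ell T\ge t_1$ for small $h$, and write $I_j=I_{\Lambda_j}$. By \eqref{e:exact}, the form $\ell^{-1}\sum_jc_j\,\dd I_j$ is cohomologous to $\alpha_0$. It is therefore the differential of a smooth function $\Theta:S^*M\to\R/\Z$.

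Using \eqref{e:integral}, solve $\omega_j\cdot\partial_\vartheta b_j=YI_j(\cdot,0)-1/T$, where $\omega_j$ is the frequency of $\Lambda_j$. Set
\[
\widetilde\Theta=\Theta-\frac h{2\ell|\xi|_g}\sum_jc_jb_j,\qquad w=\frac{2\pi}{\ell T}\,c .
\]
On $\supp c_j$ we have $XI_j=O(h^\infty)$ and $YI_j-Xb_j=1/T+O(I_j)$. Hence, on $\supp\psi(p)$,
\begin{equation}\label{e:drift}
2\pi(h^{-1}H_p+Y)\widetilde\Theta=w+r\sigma
\end{equation}
for a collar symbol $\sigma$. Let $\psi_1\in\mathcal C_c^\infty((1/8,8),[0,1])$ equal $1$ on $[1/4,4]$, and put $Q=\Op(\psi_1(p)w)$. Then (a) follows from (Q1). The first line of (d) follows from \eqref{e:sum1}, since $\int c\,\dd\mu=\ell+O(r)$.

Let $s_k=\psi(p)e^{2\pi ik\widetilde\Theta}\in\Sy$. By \eqref{e:drift}, (Q3) and (Q2),
\begin{equation}\label{e:comm}
[P,\Op(s_k)]=k\Op(s_k)Q+r\Op(\sigma_k)+O(h^\infty).
\end{equation}
Here $\sigma_k$ is a collar symbol, because $s_k$ is locally constant in the shell outside $\supp c$.

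In the shell, $|s_k|=1$ and $\{\bar s_k,s_k\}_h=0$. By (Q2), the full symbol of $\Op(s_k)^*\Op(s_k)$ there is $1+h^2r^{-4}e_k$, for a real collar symbol $e_k$. Define
\[
S_k=\Op(s_k)\big(1+h^2r^{-4}\Op(e_k)\big)^{-1/2}.
\]
The binomial series gives $S_k=\Op(s_k+h^2r^{-4}s_k')+O(h^\infty)$ for a collar symbol $s_k'$. Item (b) holds for $S_k^*S_k$ by construction. It holds for $S_kS_k^*$ because a left parametrix of an elliptic operator is also a right parametrix.

By (Q3), the correction $h^2r^{-4}s_k'$ adds to \eqref{e:comm} a collar symbol multiplied by $hr^{-5}\le r$. So (c) holds, and $R_k$ has a collar symbol. The second line of (d) follows from \eqref{e:sum2}, applied to $Q$, $R_k$ and $S_k^*R_k$.
\end{proof}

\subsection{The flow of states across an energy level}

For a bounded Borel function $F$, define
\[
\Phi_k(F):=\sum_{n\in\NN}\Big(\langle F(P)S_ku_n,S_ku_n\rangle-F(E_n)\Big).
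\]
When $F$, $F'$ and $F''$ are bounded and continuous, we expand each term by Taylor's formula
\[
F(x)=F(y)+F'(y)(x-y)+F_2(y,x)(x-y)^2,\qquad F_2(y,x)=\int_0^1(1-s)F''(y+s(x-y))\,\dd s .
\]
Put $z_n=(P-E_n)S_ku_n=kS_kQu_n+rR_ku_n$. Proposition~\ref{p:ladder} gives $\|z_n\|^2\le CJ_n+O(h^\infty)$ and
\begin{equation}\label{e:taylor}
\Phi_k(F)=\sum_{n\in\NN}\Big[\Big(\frac{2\pi k}T+O(r)\Big)J_nF'(E_n)+\langle F_2(E_n,P)z_n,z_n\rangle\Big]+O(h^\infty)\|F\|_{\mathcal C^2}.
\end{equation}
If $F'(x)=f((x-E)/R)$ with $|f(x)|+|f'(x)|\le C_0\langle x\rangle^{-2}$, then
\begin{equation}\label{e:F2}
\sup_x|F_2(y,x)|\le\frac{CC_0}R\Big\langle\frac{y-E}R\Big\rangle^{-2}.
\end{equation}
To check this, rescale to $E=0$ and $R=1$. If $|x-y|\le\langle y\rangle/2$, use the integral formula. Otherwise use $|F(x)-F(y)|\le\pi C_0$ and $|F'(y)|\le C_0\langle y\rangle^{-2}$, and divide by $(x-y)^2$.

\begin{lemma}\label{l:flow}
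Suppose that $F$ is constant on $(-\infty,\frac34h^{-2}]$ and on $[\frac43h^{-2},+\infty)$. Then
\[
\Phi_k(F)=\big(kd+o(1)\big)\big(F(+\infty)-F(-\infty)\big)+O(h^\infty)\sup|F|,
\]
where the error terms are uniform in $F$.
\end{lemma}

\begin{proof}
The functional $\Phi_k$ is linear, so it is enough to treat three cases. First, $\Phi_k(1)=O(h^\infty)$ by Proposition~\ref{p:ladder}(b).

Next, suppose that $F$ vanishes on both half-lines. If $F(E_l)\ne0$, then (Q4) and Proposition~\ref{p:ladder}(b) give $\sum_{n\in\NN}|\langle u_n,S_k^*u_l\rangle|^2=1+O(h^\infty)$. Hence
\[
\sum_{n\in\NN}\langle F(P)S_ku_n,S_ku_n\rangle=\sum_lF(E_l)\big(1+O(h^\infty)\big),
\]
and $\Phi_k(F)=O(h^\infty)\sup|F|$.

Finally, let $F'(x)=h^2f(h^2x)$, where $f\in\mathcal C_c^\infty((3/4,4/3))$ is fixed and has integral $1$. Then $|F_2|\le Ch^4$. By \eqref{e:taylor} and \eqref{e:mean}, $\Phi_k(F)$ tends to $\frac{2\pi k}T\cdot\frac{\Ar}{4\pi}=kd$.
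\end{proof}

\begin{lemma}\label{l:unit}
One has $\sup_{E\in\R}\sum_{|E_n-E|\le1}J_n<\infty$.
\end{lemma}

\begin{proof}
Let $E$ be large and $h=E^{-1/2}$. Take $\zeta\in\mathcal C_c^\infty((3/4,4/3),[0,1])$ equal to $1$ near $1$. For a fixed $R\ge1$, put
\[
F(x)=\int_{-\infty}^x\Big\langle\frac{y-E}R\Big\rangle^{-2}\zeta(h^2y)\,\dd y,\qquad D=\sum_{n\in\NN}J_n\Big\langle\frac{E_n-E}R\Big\rangle^{-2}.
\]
Since $(J_n)$ is bounded, $\sum_{n\in\NN}J_nF'(E_n)=D+O(R^2h^2)$. Lemma~\ref{l:flow} gives $|\Phi_1(F)|\le CR$. By \eqref{e:taylor} and \eqref{e:F2},
\[
\frac{2\pi}TD\le CR+C(r+R^{-1})D+o(1),
\]
with $C$ independent of $R$. Fix $R$ large enough to absorb the middle term. Then $D$ stays bounded as $E\to\infty$.
\end{proof}

\subsection{The trace formula}

\begin{proof}[Proof of Theorem~\ref{t:main}(iii)]
Choose $t_0<t_1<\kappa T$ with $\supp\widehat f\subset(-t_0,t_0)$, and apply Proposition~\ref{p:ladder} with $t_1$. By a partition of unity, we may assume that $\widehat f$ is supported in one of the intervals $[-t_0,0]$, $[-t_0/2,t_0/2]$, $[0,t_0]$. Call this interval $D$. Put $h=E^{-1/2}$, $F(x)=\int_{-\infty}^xf(y-E)\,\dd y$, and
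\[
\Gamma(s)=\sum_{n\in\NN}\Big(\langle F(P+sQ)u_n,u_n\rangle-F(E_n)\Big),\qquad s\in\R .
\]
Since $(P+sQ-E_n)u_n=sQu_n$, Taylor's formula gives
\begin{equation}\label{e:Gamma}
\Gamma(s)=s\sum_{n\in\NN}f(E_n-E)\langle Qu_n,u_n\rangle+s^2\sum_{n\in\NN}\langle F_2(E_n,P+sQ)Qu_n,Qu_n\rangle .
\end{equation}
By Proposition~\ref{p:ladder}(d), \eqref{e:F2} and Lemma~\ref{l:unit}, we have, uniformly in $h$,
\begin{equation}\label{e:Gammabounds}
|\Gamma(s)|\le C(1+s^2),\qquad\Gamma'(0)=\frac{2\pi}T\sum_nJ_nf(E_n-E)+o(1).
\end{equation}
The indices outside $\NN$ contribute $O(h^\infty)$ to the last sum, since $f$ is a Schwartz function.

\medskip\noindent\textbf{1. The values at the integers.}
Fix $k\in\Z$. Proposition~\ref{p:ladder}(c) and Duhamel's formula give $\|e^{itP}S_k-S_ke^{it(P+kQ)}\|\le Cr|t|$. Write $F''$ as a Fourier integral in the definition of $F_2$. Together with \eqref{e:F2}, this yields
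\[
\|F_2(E_n,P)S_k-S_kF_2(E_n,P+kQ)\|\le C\min\big(r,\langle E_n-E\rangle^{-2}\big).
\]
By Lemma~\ref{l:unit}, the sum of these bounds with weights $J_n$ is $O(r^{1/2})$. The term $rR_ku_n$ of $z_n$ contributes $O(r)$ to \eqref{e:taylor}. Also $S_k^*S_kQu_n=Qu_n+O(h^\infty)$. Comparing \eqref{e:taylor} with \eqref{e:Gamma}, we obtain $\Gamma(k)=\Phi_k(F)+o(1)$. Up to a uniform error $O(h^\infty)$, the function $F$ satisfies the hypothesis of Lemma~\ref{l:flow}. Therefore
\begin{equation}\label{e:integers}
\Gamma(k)=kd\int f+o(1).
\end{equation}

\medskip\noindent\textbf{2. Sampling.}
By Proposition~\ref{p:ladder}(a) and $t_0<t_1$, there is a compact interval $\Sigma\ni0$, of length less than $2\pi$, which contains $t\lambda$ for all $t\in D$, all $\lambda$ in the spectrum of $Q$ and all small $h$. Choose a smooth $2\pi$-periodic function equal to $iy$ near $\Sigma$. Its Fourier series gives
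\begin{equation}\label{e:fourier}
iy=\sum_{k\in\Z}\beta_ke^{iky}\qquad\text{for $y$ near }\Sigma .
\end{equation}
The coefficients $\beta_k$ decay rapidly and do not depend on $h$. Evaluating \eqref{e:fourier} and its derivative at $0$ gives $\sum\beta_k=0$ and $\sum k\beta_k=1$.

For $t\in D$, the function $G_{n,t}(s)=\langle e^{it(P+sQ)}u_n,u_n\rangle$ is entire. By the Trotter product formula,
\[
|G_{n,t}(s)|\le\exp\Big(\max_{y\in\Sigma}\,(-y\operatorname{Im}s)\Big).
\]
By the Paley--Wiener--Schwartz theorem, $G_{n,t}(s)$ is the pairing of $y\mapsto e^{isy}$ with a distribution supported in $\Sigma$. Thus \eqref{e:fourier} implies $G_{n,t}'(0)=\sum_k\beta_kG_{n,t}(k)$. Now
\[
\Gamma(s)=\sum_{n\in\NN}\frac1{2\pi}\int\widehat f(t)\,e^{-itE}\,\frac{G_{n,t}(s)-G_{n,t}(0)}{it}\,\dd t,
\]
and $|G_{n,t}'(s)|\le|t|\,\|Q\|$ for real $s$. We may therefore differentiate and sum under the integral sign, which gives $\Gamma'(0)=\sum_k\beta_k\Gamma(k)$. By \eqref{e:Gammabounds}, \eqref{e:integers} and dominated convergence, $\Gamma'(0)\to d\int f$. Since $d\,T/2\pi=\Ar/4\pi$, this proves \eqref{e:trace}.

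\medskip\noindent\textbf{3. Sharp windows.}
For $t_0<\kappa T$, Selberg's functions \cite{Va} satisfy $f_-\le\one_{[0,R]}\le f_+$, $f_\pm(x)=O(\langle x\rangle^{-2})$, $\supp\widehat f_\pm\subset[-t_0,t_0]$ and $\int f_\pm=R\pm2\pi/t_0$. Formula \eqref{e:trace} extends to them. Indeed, multiply them by $\phi(\varepsilon x)$, with $\widehat\phi\in\mathcal C_c^\infty(\R)$ and $\phi(0)=1$, and use Lemma~\ref{l:unit} to let $\varepsilon\to0$ uniformly in $E$. The left-hand side of \eqref{e:weyl} is thus at most $\Ar/(2t_0)$, which tends to $d/\kappa$ as $t_0\to\kappa T$.
\end{proof}

\subsection{Gaps and nearly flat metrics}

\begin{proof}[Proof of Theorem~\ref{t:gaps}]
Fix $t_1<\kappa T$. We show that $(E,E+2\pi/t_1+o(1)]$ contains at least $d$ eigenvalues as $E\to\infty$. Taking $E=E_n$ and letting $t_1\to\kappa T$ then proves the theorem. Put
\[
h=E^{-1/2},\quad S=S_1,\quad\Pi=\one_{(-\infty,E]}(P),\quad Z=\one_{[0.9,1.1]}(h^2P),\quad\Pi'=ZS\Pi S^*Z .
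\]
Split $Z=Z_1+Z_2+Z_3$ according to the intervals $[0.9,0.95)$, $[0.95,1.05]$ and $(1.05,1.1]$. By (Q4) and Proposition~\ref{p:ladder}(b), we have, up to $O(h^\infty)$,
\[
S\Pi S^*Z_1=Z_1,\qquad(1-Z)S\Pi S^*Z_2=0,\qquad S\Pi S^*Z_3=0 .
\]
Hence $(1-Z)S\Pi S^*Z=O(h^\infty)$, and so $\Pi'^2=\Pi'+O(h^\infty)$.

Expanding in the eigenbasis and using the same two facts, we see that $\Tr\Pi'-\Tr(Z\Pi)$ and $\Phi_1(\one_{(E,\infty)})$ are both equal to
\[
\|(1-\Pi)S\Pi\|_{\mathrm{HS}}^2-\|\Pi S(1-\Pi)\|_{\mathrm{HS}}^2+O(h^\infty).
\]
By Lemma~\ref{l:flow}, this is $d+o(1)$. Let $\mathcal V\subset\operatorname{Ran}Z$ be the spectral subspace of $\Pi'$ for the eigenvalues larger than $1/2$. All eigenvalues of $\Pi'$ lie within $O(h^\infty)$ of $\{0,1\}$, and $Z$ has rank $O(h^{-2})$. So, for small $h$,
\[
\dim\mathcal V=\operatorname{rank}(Z\Pi)+d .
\]

Let $v\in\mathcal V$ be a unit vector and put $u=\Pi S^*v$. Both $\|u\|$ and $\|S^*v\|$ equal $1+O(h^\infty)$. Therefore $S^*v=u+O(h^\infty)$ and $v=Su+O(h^\infty)$. Since $\|Pu\|+\|Pv\|=O(h^{-2})$, Proposition~\ref{p:ladder} gives
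\[
\langle Pv,v\rangle=\langle PSu,v\rangle+O(h^\infty)=\langle(P+Q)u,u\rangle+O(r)\le E+\frac{2\pi}{t_1}+o(1).
\]
By the min-max principle, the restriction of $P$ to $\operatorname{Ran}Z$ has at least $\operatorname{rank}(Z\Pi)+d$ eigenvalues not exceeding this bound. Exactly $\operatorname{rank}(Z\Pi)$ of them are at most $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
Suppose that $x_n\ge0$ has Ces\`aro mean $1$ and $\limsup x_n\le1/\kappa$. Then $(x_n-1)_+\le(1-\kappa)x_n+o(1)$, so
\[
\limsup_{N\to\infty}\frac1N\sum_{n\le N}|x_n-1|\le2(1-\kappa).
\]
By Weyl's law and Theorem~\ref{t:gaps}, this applies to $x_n=\Ar(E_{n+d}-E_n)/(4\pi d)$, which gives the second estimate. It also applies to $x_n=J_n$. The first estimate then follows from Theorem~\ref{t:main}(ii) and the inequality
\[
\Big|W_n(a)-\int a\,\dd\mu\Big|\le\Big|W_n(a)-J_n\int_\KK a\,\dd\mu\Big|+\big(|J_n-1|+1-\kappa\big)\sup|a| .\qedhere
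\]
\end{proof}

\section{Integrable bands at and beyond the Heisenberg time}\label{s:bands}

\begin{lemma}\label{l:twist}
In a band, the flow is uniquely ergodic on all but countably many leaves, and almost every leaf is a KAM torus. Moreover, $\int YI\,\dd m_I=1/T$ on every leaf.
\end{lemma}

\begin{proof}
A leaf is the graph of a unit one-form $\eta=\eta_I$ whose dual field $\eta^\sharp$ has geodesic integral curves. Thus $\dd\eta(\eta^\sharp,\cdot)=0$, and $\eta$ is closed because $\dim M=2$. Let primes denote derivatives in $I$. The forms $\eta'$ and $\eta''$ are closed, $\eta'$ has no zero, and
\[
\eta'(\eta^\sharp)=0,\qquad\eta''(\eta^\sharp)=-|\eta'|_g^2<0 .
\]
The primitives of the closed coframe $(\eta,\eta')$ identify $M$ with the quotient of $\R^2$ by a lattice, and in these coordinates the flow on the leaf is linear. Its rotation vector $\varrho\in H_1(M,\R)$ satisfies $[\eta']\cdot\varrho=0$ and $[\eta'']\cdot\varrho<0$. Also $[\eta']\ne0$, since $\eta'$ has no zero. So $[\eta']$ and $[\eta'']$ are linearly independent, and the direction of $\varrho$ has nonzero derivative in $I$. This proves the first assertion.

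For the second, let $\chi$ be smooth with compact support in the range of $I$. Integrating first in the fibres,
\[
\int\chi(I)\,YI\,\dd\mu=\frac1{2\pi\Ar}\int_M2B\,\dd\mathrm{vol}_g\int\chi=\frac1T\int\chi .\qedhere
\]
\end{proof}

For example, consider a Liouville metric $(U_1(x_1)+U_2(x_2))(\dd x_1^2+\dd x_2^2)$. The graphs $\xi_1=\pm\sqrt{U_1+s}$, $\xi_2=\pm\sqrt{U_2-s}$, with $-\min U_1<s<\min U_2$, form four bands. Hence $\kappa>0$.

\begin{proof}[Proof of Theorem~\ref{t:bands}]
We use (Q3) for symbols independent of $h$, with an energy cutoff equal to $1$ near $[e_1,e_2]$. Since $\tau_h\to\infty$, testing against $a/|\xi|_g$ shows that $\nu_t$ is $\varphi^t$-invariant for a.e.\ $t$. Let $\varepsilon=\lim(h\tau_h)^{-1}$, which is $1$ in case (i) and $0$ in case (ii). If $G\in\mathcal C^\infty(S^*M)$ satisfies $XG=0$, then for every $\zeta\in\mathcal C_c^\infty(\R)$,
\begin{equation}\label{e:transport}
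\varepsilon\int\zeta'(t)\,\nu_t(G)\,\dd t+\int\zeta(t)\,\nu_t(YG)\,\dd t=0 .
\end{equation}

Fix a leaf $\{I=I_*\}$ of a band. For small $\delta>0$, choose $G=G(I)$, supported in a fixed compact part of the band, with $|G|\le C\delta$, $G'\ge-C\delta$ and $G'(I_*)=1$. Since $YI=2B\,\partial_\theta I>0$, identity \eqref{e:transport} gives, for $\zeta\ge0$,
\[
\int\zeta(t)\,\nu_t(\{I=I_*\})\,\dd t\le C_\zeta\,\delta .
\]
Letting $\delta\to0$, we find that for a.e.\ $t$ the measure $\nu_t$ gives no mass to the countably many exceptional leaves of Lemma~\ref{l:twist}. On the other leaves, $m_I$ is the only invariant probability measure. So $\nu_t=\int m_I\,\lambda_t(\dd I)$ on the band, and
\[
\nu_t\big(\chi(I)\,YI\big)=\frac1T\int\chi\,\dd\lambda_t
\]
for compactly supported $\chi$. Now \eqref{e:transport} reads $\varepsilon\,\partial_t\lambda_t+T^{-1}\partial_I\lambda_t=0$, which proves (i).

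In case (ii), it follows that $\lambda_t$ is a multiple of $\dd I$ on each band. Consider two bands, with coordinates $I$ and $\widetilde I$, and cutoffs $\chi$ and $\widetilde\chi$ of integral $1$. The closed forms $\chi(I)\,\dd I$ and $\widetilde\chi(\widetilde I)\,\dd\widetilde I$ are Poincar\'e dual to KAM tori $\Lambda$ and $\widetilde\Lambda$ lying in the two bands. These tori are equal or bound the region $(\Lambda,\widetilde\Lambda)$. So the difference of the two forms is $\dd G$ for a smooth function $G$ with $XG=0$. By \eqref{e:transport}, the two multiples agree for a.e.\ $t$. Since countably many bands cover $\mathcal U$, this proves (ii). The statement on eigenfunctions is the case of stationary solutions.
\end{proof}

\appendix
\section{Appendix}

\subsection{The KAM set}\label{a:kam}

\begin{lemma}\label{l:exhaust}
The set $\KK$ is $\mu$-measurable, and $\kappa$ is the supremum of $\mu(K)$ over the unions $K$ of uniform families.
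\end{lemma}

\begin{proof}
Let $\mathcal P_j$ be the set of pairs $(\iota,\omega)$ as in Definition~\ref{d:kam} with $\gamma=1/j$ and $\tau=j$. It is locally closed in $\mathcal C^\infty(\T^2,S^*M)\times\R^2$, hence Polish. Let $\KK_j$ be the image of $\mathcal P_j\times\T^2$ under the continuous map $(\iota,\omega,\vartheta)\mapsto\iota(\vartheta)$. A continuous image of a Polish space is measurable for every finite Borel measure. By Choquet's capacitability theorem, its measure is the supremum of the measures of the images of compact sets \cite[\S\S29--30]{Ke}. The lemma follows, since the sets $\KK_j$ increase to $\KK$.
\end{proof}

We use the KAM theorem in the following form \cite{Pos}. Let $H_0(\xi)$ be a positive definite quadratic form and let $\Omega\subset\R^2$ be a bounded annulus. If a smooth Hamiltonian $H$ tends to $H_0$ in $\mathcal C^\infty(\T^2\times\overline\Omega)$, then all of $\T^2\times\Omega$, except a set whose measure tends to zero, is filled with smooth invariant graphs on which the flow is smoothly conjugate to a Diophantine linear flow. Apply this to $H=|\xi|_g^2$. Each such graph lies in one energy level and rescales to a KAM torus in $S^*M$. Hence $\kappa\to1$ as $g$ tends to a flat metric.

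\subsection{Optimality of the gap estimate}\label{a:sharp}

\begin{proposition}
Let $d\ge1$, $\kappa_0\in(0,1)$ and $\varepsilon>0$. There are a metric and a connection of flux $2\pi d$ such that $|\kappa-\kappa_0|<\varepsilon$ and, with $V=0$,
\[
\limsup_{n\to\infty}\,(E_{n+d}-E_n)\ge(1-\varepsilon)\frac{4\pi d}{\kappa\Ar}.
\]
\end{proposition}

\begin{proof}
Take $g=\dd y^2+\rho(y)^2\dd x^2$, with $x\in\R/2\pi\Z$ and $y\in\R/l\Z$. Let $\rho(y)=\cos y$ on the belt $|y|\le y_0<\pi/2$, and $\cos y_0-\delta\le\rho\le\cos y_0$ elsewhere. The subset $\{|\xi_x|>\cos y_0\}$ of $S^*M$ consists of great circles contained in the belt, so it does not meet $\KK$. Its measure is
\[
\beta=4\pi(1-\cos y_0)/\Ar .
\]
The set $\{|\xi_x|<\min\rho\}$ consists of two bands. By Lemma~\ref{l:twist}, $\kappa=1-\beta-o(1)$ as $\delta\to0$. We choose $y_0$ close to $\pi/2$, and then $l$, so that $\beta\to1-\kappa_0$. We take $B$ supported outside the belt and choose the connection to be trivial on the belt.

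Fix $\eta>0$. The spherical harmonics $Y_j^m$ with $|m|\ge(\cos y_0+\eta)j$ are $O(j^{-\infty})$, with all their derivatives, outside a smaller belt. Cutting them off in $y$ gives $2(1-\cos y_0-\eta)j+O(1)$ orthogonal quasimodes of $P$, with quasi-eigenvalue $j(j+1)$ and error $O(j^{-\infty})$. So $P$ has at least that many eigenvalues within distance $1$ of $j(j+1)$.

Since $\eta$ is arbitrary, Weyl's law shows that at most $(1-\beta+o(1))\Ar E/4\pi$ eigenvalues below $E$ lie outside these windows. The complement of the windows in $[0,E]$ consists of $O(E^{1/2})$ intervals, of total length $E-O(E^{1/2})$. If $\gamma_*=\limsup(E_{n+d}-E_n)$, it therefore contains at least $(d/\gamma_*-o(1))E$ eigenvalues. Hence $\gamma_*\ge4\pi d/((1-\beta)\Ar)$, and it remains to take $\delta$ small.
\end{proof}

\end{document}
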